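\documentclass[10pt]{amsart}
\usepackage[a4paper,total={6in,8in}]{geometry}
\usepackage{amsmath,amssymb,amsthm,esint}
\newcommand{\R}{\mathbb{R}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Dd}{\mathfrak{D}}
\newcommand{\Oo}{\mathcal{O}}
\newcommand{\step}[2]{\par\medskip\noindent\emph{Step #1: #2}\par\nobreak\smallskip}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\tr}{tr}
\newtheorem{definition}{Definition}
\newtheorem{lemma}{Lemma}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{proposition}{Proposition}
\newtheorem{remark}{Remark}

\title[Self-gravitating Landau and Landau-Fermi-Dirac gases]{Long-time behaviour of
self-gravitating Landau and Landau-Fermi-Dirac gases}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We study the Vlasov-Poisson-Landau system with Newtonian attraction in $\R^3$, for data
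of any size and without symmetry. For fermions, we construct global weak solutions and
prove that, outside a set of times of logarithmic size, they are locally close to a
configuration of cold, rigidly rotating stars. At least one star is present if the
energy is negative. For classical particles, we prove that no solution of negative
energy is both global and bounded, which is a form of the gravothermal catastrophe.

The proofs combine velocity averaging with the partial ellipticity of the collision
kernel, in a form that survives saturation. The limits obtained in this way are
identified by a rigidity theorem for solutions of the Vlasov equation that fill a ball
of velocities at each point.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A large system of particles held together by gravity, such as a star cluster, is
described by a density $f=f(t,x,v)$ on $\R^3_x\times\R^3_v$. Each particle moves in the
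mean field of the others and is slowly deflected by two-body encounters. Since Newton's
and Coulomb's laws have the same form, the encounters are modelled by the Landau
operator \cite{BT}. With the physical constants set to one, the system is
\begin{equation}\label{eq:main}
\partial_tf+v\cdot\nabla_xf-\nabla\phi\cdot\nabla_vf=Q(f),\qquad
\phi=-\frac1{4\pi|x|}*\rho,\qquad \rho=\int f\,dv,
\end{equation}
where, with $z=v-v_*$, $f_*=f(t,x,v_*)$ and $G=f(1-\delta f)$,
\[
Q(f)=\Div_v\int a(z)\big(G_*\nabla_vf-G\nabla_{v_*}f_*\big)\,dv_*,\qquad
a(z)=\frac{|z|^2I-z\otimes z}{|z|^3}.
\]
For $\delta=0$ this is the classical model. For $\delta=1$, $Q$ is the
Landau-Fermi-Dirac (LFD) operator, and solutions obey the Pauli bound $0\le f\le1$.

Formally, the mass and the energy
\[
M(f)=\iint f\,dxdv,\qquad E(f)=\frac12\iint|v|^2f\,dxdv+\frac12\int\rho\phi\,dx
\]
are conserved, and the entropy
\[
S(f)=-\iint\big[f\log f+\delta(1-f)\log(1-f)\big]\,dxdv
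\]
increases. However, $S$ has no maximum at fixed $M$ and $E$, so the usual picture of
relaxation to thermal equilibrium does not apply.

Two predictions take its place. For classical particles, Antonov \cite{Ant} and
Lynden-Bell and Wood \cite{LBW} argued that a bound system develops an ever denser core
inside an expanding halo. This \emph{gravothermal catastrophe} is seen in numerical
solutions of the orbit-averaged equation \cite{Cohn}. For fermions, the exclusion
principle is expected to stop the contraction and leave a cold degenerate core, that
is, a white dwarf. This idea goes back to Fowler \cite{Fow}; see \cite{Cha} for a
review. To our knowledge, neither prediction has been proved for the kinetic equation.

The mathematical results closest to these questions are the following. Without the
field, Lions \cite{Lio} and Villani \cite{Vil} developed a large-data theory for the
Landau equation. Sampaio \cite{Sam} constructed global weak solutions of the LFD
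equation, and Golding and Henderson \cite{GH} recently obtained global smooth ones.
Finite-time singularities of the Landau equation have been constructed for very hard,
non-physical kernels \cite{BCG}, while several blow-up mechanisms have been excluded
for the Coulomb kernel \cite{BGS,GHS}. Large-time limits have been found by compactness
for the Vlasov-Poisson-Boltzmann and Vlasov-Poisson-Fokker-Planck systems \cite{DD,BD},
where they are Maxwellian or zero. For the collisionless gravitational system, a large
class of spherical steady states is orbitally stable \cite{LMR}, which does not say
that solutions approach them.

In this paper we prove a form of both predictions. Our starting point is the method of
\cite{Sam}, which builds on \cite{Lio}: velocity averaging gives compactness in $(t,x)$,
and the partial ellipticity of $a$ gives compactness in $v$ outside a small set of
$(t,x)$. We apply it to translates of one solution. In \cite{Sam} the method stops at
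saturated states, where $f\in\{0,1\}$ and the diffusion vanishes. These are exactly the
states that attract the dynamics of \eqref{eq:main}, so we must first extend the method
to them. We must then classify the limits, which have very little regularity.

\section{Main results}

We write $B_L$ for the ball of radius $L$ centred at $0$, and $b=\Div a=-2z/|z|^3$. A
\emph{weak solution} of \eqref{eq:main} is a bounded function $f\ge0$, with $f\le1$ if
$\delta=1$, that is weakly-$*$ continuous in time, has bounded mass and kinetic energy,
and solves \eqref{eq:main} in distributions with
\begin{equation}\label{eq:weak}
\int Q(f)\psi\,dv=\int f\,(a*G):\nabla_v^2\psi+\big[f\,(b*G)+G\,(b*f)\big]\cdot\nabla_v\psi\,dv .
\end{equation}

For $\delta=1$, every $\{0,1\}$-valued solution of the collisionless system is a weak
solution, as observed in \cite{Sam}. The entropy inequality must therefore be stated in
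a way that detects saturated states. To a bounded function $f(v)$ we associate two
distributions in $(v,v_*)\in\R^6$,
\[
J=z\times(G_*\nabla f-G\nabla_*f_*),\qquad m=(z\times\nabla f)\otimes(z\times\nabla_*f_*).
\]
They are well defined because each derivative acts on the only factor $f$ or $G$ that
depends on its variable. Given a weight $\zeta(z)\ge0$, we set
\begin{equation}\label{eq:D}
\Dd_\zeta(f)=\max\Big\{\sup_{w,\Phi}\Big(\langle J,w\Phi\rangle-\frac12\iint wGG_*|\Phi|^2\Big),\
\sup_{w,\Psi}\,\langle m,w(\Psi-I)\rangle\Big\}.
\end{equation}
Here $w\in C_c^\infty(\R^6)$ satisfies $0\le w\le\zeta$, $\Phi$ is a smooth vector
field, and $\Psi$ is a smooth matrix field of operator norm at most one. We write
$\Dd$ when $\zeta=|z|^{-3}$. If $f\in H^1_{loc}$, then
\begin{equation}\label{eq:DleD}
\Dd_\zeta(f)\le D_\zeta(f):=\frac12\iint_{GG_*>0}\zeta\,\frac{|J|^2}{GG_*}\,dvdv_* .
\end{equation}
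Indeed, $\nabla f=0$ a.e.\ on $\{G=0\}$. The first supremum is then bounded by Young's
inequality, and the second by $|p||q|-p\cdot q\le\frac12|\alpha p-q/\alpha|^2$ with
$p=z\times\nabla f$, $q=z\times\nabla_*f_*$ and $\alpha^2=G_*/G$. For $\zeta=|z|^{-3}$,
$D_\zeta$ is the usual entropy dissipation.

\begin{definition}\label{def:sol}
A weak solution on $[0,\infty)$ with initial datum $f_0$ is \emph{dissipative} if, for
all $t\ge0$,
\begin{gather*}
M(f(t))=M(f_0),\qquad E(f(t))\le E(f_0),\qquad \iint|x|^2f(t)\,dxdv\le C(1+t)^2,\\
S(f(t))\ge S(f_0)+\int_0^t\!\!\int\Dd(f(s,x,\cdot))\,dxds .
\end{gather*}
\end{definition}

By \eqref{eq:DleD}, a global bounded classical solution is dissipative as soon as it
decays fast enough for the conservation laws and the H-theorem to hold. We next
describe the asymptotic states.

\begin{definition}\label{def:star}
A \emph{stellar configuration} is a weak solution $g$ of the collisionless system
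(\eqref{eq:main} with $Q=0$), defined for all $t\in\R$, of the form
\[
g(t,x,v)=\one_{|v-u(t,x)|<R(t,x)}.
\]
We require that $\{R(t,\cdot)>0\}$ be a disjoint union of at most countably many
connected open sets $V_j(t)$, the \emph{stars}, with two properties.

1) Rigid motion: on $V_j(t)$ we have $u=c_j'(t)+\omega_j\times(x-c_j(t))$ with
$\omega_j$ constant, and both $V_j$ and $R$ are carried by this flow.

2) Hydrostatic balance: $R(t,\cdot)$ is continuous on $\overline{V_j(t)}$ and vanishes
on $\partial V_j(t)$, and
\[
\tfrac12R^2+\phi-\tfrac12|\omega_j\times(x-c_j)|^2+c_j''\cdot x\quad\text{is constant on }V_j(t).
\]
\end{definition}

The zero function is allowed. Since $\rho=\frac{4\pi}3R^3$, property 2) is the equation
of a uniformly rotating star with pressure proportional to $\rho^{5/3}$. Our first
result says that a self-gravitating Fermi gas resolves into such stars.

\begin{theorem}\label{thm:fermi}
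Let $\delta=1$, $0\le f_0\le1$ and $\iint(1+|x|^2+|v|^2)f_0<\infty$. Then
\eqref{eq:main} has a dissipative solution, and every dissipative solution $f$ has the
following properties.

1) For all $\eta,L>0$ there is a set of times $\mathcal B$ with
$|\mathcal B\cap[0,T]|\le C\log(2+T)$ for all $T$, such that for every
$t\notin\mathcal B$ and every $x_0\in\R^3$, some stellar configuration $g$ satisfies
\[
\int_{B_L}\int_{\R^3}|f(t,x_0+x,v)-g(0,x,v)|\,dvdx\le\eta .
\]

2) If $E(f_0)<0$, there are $c,L_0>0$ and points $x(t)$ such that
$\int_{B_{L_0}}\rho(t,x(t)+x)\,dx\ge c$ for all $t\ge0$. In particular, $g\neq0$ in
1) when $x_0=x(t)$, $L\ge L_0$ and $\eta<c$.
\end{theorem}

In spherical symmetry only one family of stars remains. For each $M>0$ there is a
unique radial steady state of mass $M$ of the form $W_M=\one_{|v|^2/2+\phi<\mu}$. It is
the white dwarf given by the Lane-Emden equation of index $3/2$, and
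$E(W_M)=-c_*M^{7/3}$ with $c_*>0$ \cite{Chan}. We set $W_0=0$.

\begin{corollary}\label{cor:radial}
If $f_0$ is spherically symmetric, there is a spherically symmetric dissipative
solution. For every such solution, statement 1) holds at $x_0=0$ with $g=W_M$, where
$M=M(t)$ satisfies $M\le M(f_0)$ and $c_*M^{7/3}\ge-E(f_0)$.
\end{corollary}

Classical particles have no state of this kind to settle into.

\begin{theorem}\label{thm:classical}
Let $\delta=0$. There is no dissipative solution of \eqref{eq:main} with $E(f_0)<0$.
Thus a classical, rapidly decaying solution of negative energy either ceases to exist
in that class in finite time, or satisfies $\sup_{t\ge0}\|f(t)\|_{L^\infty}=\infty$.
\end{theorem}

Note that any nonzero Schwartz datum $f_0\geq0$ has negative energy after
multiplication by a large constant.

\begin{remark}
We do not prove that the masses and spins of the stars converge, or that the
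exceptional times can be removed. Theorem \ref{thm:classical} does not decide whether
the collapse takes finite or infinite time. Uniqueness and smoothness of dissipative
solutions are not addressed.
\end{remark}

Section \ref{sec:compact} proves the compactness result, and Section \ref{sec:cauchy}
uses it to construct dissipative solutions. Section \ref{sec:rigid} classifies the
solutions without dissipation. Theorems \ref{thm:classical} and \ref{thm:fermi} are
proved in Sections \ref{sec:classical} and \ref{sec:fermi}.

\section{A compactness result}\label{sec:compact}

Throughout, $0\le f\le\Lambda$, and constants may depend on $\Lambda$. For $0<\eps<1$,
choose a radial function $\zeta_\eps\in C_c^\infty(\R^3)$ with
$0\le\zeta_\eps\le|z|^{-3}$, equal to $|z|^{-3}$ for $\eps\le|z|\le1/\eps$, and at
least $\eps^{-3}$ for $|z|\le\eps$. Let $\zeta_0=|z|^{-3}$. For $\eps\ge0$ we put
\[
a_\eps=\zeta_\eps(|z|^2I-z\otimes z),\qquad b_\eps=\Div a_\eps=-2\zeta_\eps z,\qquad
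\phi_\eps=-\frac{1}{4\pi\sqrt{|x|^2+\eps^2}}*\rho ,
\]
and $\Dd_\eps=\Dd_{\zeta_\eps}$. With $Q_\eps$ the operator of kernel $a_\eps$, consider
\begin{equation}\label{eq:approx}
\partial_tf+v\cdot\nabla_xf-\nabla\phi_\eps\cdot\nabla_vf=Q_\eps(f)+\eps\Delta_vf .
\end{equation}
For $\eps=0$ this is \eqref{eq:main}. We recall the standard bound
$\rho^{5/3}\le C\int|v|^2f\,dv$. If the mass and kinetic energy are bounded, it gives,
uniformly in $t$ and $\eps$,
\begin{equation}\label{eq:field}
\|\rho\|_{L^{5/3}}+\|\nabla^2\phi_\eps\|_{L^{5/3}}+\|\nabla\phi_\eps\|_{L^{15/4}}+\|\phi_\eps\|_{L^\infty}\le C .
\end{equation}
Moreover, $|a_\eps|*f+|b_\eps|*f\le C(1+\rho)$.

\begin{proposition}\label{prop:compact}
Let $\eps_n\ge0$ tend to zero. Let $f^n\le\Lambda$ be weak solutions of
\eqref{eq:approx} with $\eps=\eps_n$, on time intervals that exhaust an interval $I$.
Assume that their mass and kinetic energy are uniformly bounded, and that
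$\int_{I'}\int\Dd_{\eps_n}(f^n)\,dxdt$ is bounded for each compact interval $I'\subset I$.

Then a subsequence converges in $L^1_{loc}(I\times\R^3_x;L^1(\R^3_v))$, and weakly-$*$
at each time, to a weak solution $f$ of \eqref{eq:main}. Moreover,
\[
\int_{I'}\int\Dd(f)\,dxdt\le\liminf_{n\to\infty}\int_{I'}\int\Dd_{\eps_n}(f^n)\,dxdt .
\]
\end{proposition}

\subsection{Partial ellipticity at saturation: compactness in velocity}

We extract $\nabla f$ from the dissipation by integrating in $v_*$ against explicit
functions, a device due to Desvillettes \cite{Des}. Applied to $J$, it needs a lower
bound on $G$. We apply it to $m$, which does not contain $G$.

Let $f=f(v)$ have mass $\rho>0$, mean velocity $u$ and
$\int(1+|v|^2)f\le N$. Put $y=v-u$. Let $\chi\in C_c^\infty(B_2)$ satisfy
$0\le\chi\le1$ and $\chi=1$ on $B_1$, and let $\chi_K=\chi(v_*/K)$. The field
$e_j\times z$ is divergence free in $v_*$, so an integration by parts gives
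\begin{equation}\label{eq:Y}
\int m_{ij}\chi_K\,dv_*=(Y^j_K\times\nabla f)_i,\qquad
Y^j_K=\int f_*\Big[\chi_K\,e_j\times z-z\,(e_j\times z)\cdot\nabla\chi_K\Big]dv_* .
\end{equation}
Each $Y_K^j$ is a polynomial in $v$ of degree at most two, and
$Y^j_K=\rho\,e_j\times y+O(N/K)$ locally uniformly. For $p\in\R^3$,
\begin{equation}\label{eq:alg}
\big((e_j\times y)\times p\big)_i=y_ip_j-(y\cdot p)I_{ij},\qquad
|y\otimes p-(y\cdot p)I|\ge|y||p| .
\end{equation}
Let $\varrho_r$ be a standard mollifier in $v$.

\begin{lemma}\label{lem:v}
For all $N,\eta>0$ there is $r>0$ such that, if $0\le\eps\le r$ and
$\int(1+|v|^2)f+\Dd_\eps(f)\le N$, then $\|f-f*\varrho_r\|_{L^1}\le\eta$.
\end{lemma}
\begin{proof}
We may assume that $\rho\ge\eta/2$. Fix $L$ large and $\sigma$ small, depending only on
$N$ and $\eta$, so that $f$ has mass at most $\eta/8$ in
$B_{L-2}^c\cup B_{3\sigma}(u)$. It suffices to bound the total variation of $f$ on
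$\mathcal A=B_L\setminus\overline{B_\sigma(u)}$ in terms of $N$ and $\eta$.

By \eqref{eq:alg} we can fix $K=K(N,\eta)$ such that, on $\mathcal A$, the linear map
$p\mapsto(Y^j_K\times p)_{j}$ has a smooth left inverse of norm at most
$2/(\rho\sigma)$. Choose $w\in C_c^\infty(\R^6)$ equal to a constant $c>0$ on
$B_L\times B_{2K}$, with $0\le w\le\zeta_\eps$ for all small $\eps$. Let $\Psi(v)$ be a
smooth matrix field of norm at most one, supported in $\mathcal A$. Using $\Psi\chi_K$
in \eqref{eq:D}, we get
\[
c\,\langle m,\Psi\chi_K\rangle\le N+\langle\tr m,w\rangle\le C,
\]
since both derivatives in $m$ can be moved onto $w$. By \eqref{eq:Y}, the
distributions $Y_K^j\times\nabla f$ are measures of bounded mass on $\mathcal A$.
Applying the left inverse gives the same for $\nabla f$.
\end{proof}

The same identities determine the states without dissipation.

\begin{lemma}\label{lem:zero}
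Let $\int(1+|v|^2)f<\infty$, $\rho>0$ and $\Dd(f)=0$. Then either
\[
\log\frac f{1-\delta f}=\frac{\mu-|v-u|^2/2}{\theta}\quad\text{for some }\mu\in\R,\ \theta>0,
\]
or $\delta=1$ and $f$ is the indicator function of a ball centred at $u$. In both cases
$Q(f)=0$.
\end{lemma}
\begin{proof}
We have $\langle m,w(\Psi-I)\rangle\le0$ for all $w\ge0$. Taking $\Psi=0$ gives
$\tr m\ge0$. Taking for $\Psi$ constant rotations close to $I$ shows that $m$ is
symmetric. Letting $K\to\infty$ in \eqref{eq:Y} and using \eqref{eq:alg}, we find
$y\times\nabla f=0$ and $y\cdot\nabla f\le0$. So $f$ is a nonincreasing function of
$|y|$. If $G=0$ a.e., then $\delta=1$, $f$ is the indicator of a ball, and every term
of \eqref{eq:weak} vanishes.

Otherwise, $\alpha=\frac13\int G|y|^2\,dv>0$. Rescaling $\Phi$ in \eqref{eq:D} shows
that $J=0$. We integrate this identity in $v_*$ against $e\cdot(v_*-u)\chi_K$, with $e$
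a constant vector, and let $K\to\infty$. Since $f$ is radial about $u$, the result is
$\alpha\,e\times\nabla f=-\rho\,G\,e\times y$. Thus $\nabla f=-Gy/\theta$ with
$\theta=\alpha/\rho$. This is an ordinary differential equation in $|y|$, whose
nonconstant solutions are those stated. They are smooth, so $J=0$ gives $Q(f)=0$.
\end{proof}

\subsection{Velocity averages and strong compactness}

We use the following case of \cite[Theorem 1.1.8]{BGP}. \emph{Let $f^n$ be bounded in
$L^p_{loc}$ with $p>1$, and let
$\partial_tf^n+v\cdot\nabla_xf^n=\sum_{|\beta|\le2}\partial_v^\beta h^n_\beta$ with
$h_\beta^n$ bounded in $L^1_{loc}$. Then $\int f^n\psi\,dv$ is relatively compact in
$L^1_{loc}$ for each $\psi\in C_c^\infty(\R^3_v)$.}

\begin{proof}[Proof of Proposition \ref{prop:compact}]
By \eqref{eq:weak} and \eqref{eq:field}, the equation has the form above with
$h^n_\beta$ bounded in $L^\infty_tL^1_{loc}$. By the Arzel\`a-Ascoli theorem, a
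subsequence converges weakly-$*$ at each time to a weakly-$*$ continuous $f$. Let
$\mathcal K$ be a compact set of points $(t,x)$. By the averaging lemma and the energy
bound, $f^n*\varrho_r\to f*\varrho_r$ in $L^1(\mathcal K\times\R^3)$ for each $r$.

The hypothesis of Lemma \ref{lem:v} holds for $f^n(t,x,\cdot)$ outside a subset of
$\mathcal K$ of measure at most $C/N$. The integral of $\rho^n$ over this subset is at
most $CN^{-2/5}$, by \eqref{eq:field}. Hence, for $r=r(N,\eta)$ and $n$ large,
\[
\|f^n-f^n*\varrho_r\|_{L^1(\mathcal K\times\R^3)}\le\eta|\mathcal K|+CN^{-2/5}.
\]
Since $\eta$ and $N$ are arbitrary, $f^n\to f$ in $L^1(\mathcal K\times\R^3)$.

The kernels $a_{\eps_n}$, $b_{\eps_n}$ and those defining $\nabla\phi_{\eps_n}$
converge in $L^1_{loc}$ and tend to zero at infinity uniformly in $n$. So all the
coefficients converge in $L^1_{loc}$, and $f$ solves \eqref{eq:main}. Finally, each
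expression under a supremum in \eqref{eq:D} is continuous under bounded convergence in
$L^1_{loc}(\R^3_v)$, and each $w$ admissible for $\zeta_0$ is admissible for
$\zeta_\eps$ when $\eps$ is small. Along a subsequence that attains the lower limit and
converges in $L^1_v$ for a.e.\ $(t,x)$, we get $\Dd(f)\le\liminf\Dd_{\eps_n}(f^n)$
a.e. Fatou's lemma concludes the proof.
\end{proof}

\section{Cauchy theory}\label{sec:cauchy}

\begin{proposition}\label{prop:exist}
Under the assumptions of Theorem \ref{thm:fermi}, there is a dissipative solution. It
can be taken spherically symmetric if $f_0$ is.
\end{proposition}
\begin{proof}
\step{1}{The approximate equation}
Fix $\eps>0$. We solve \eqref{eq:approx} on $[0,1/\eps]$ with datum
$f_0^\eps=f_0\one_{|x|+|v|\le1/\eps}$. Let $\|\cdot\|_\star$ be the norm of
$L^2((1+|x|^2+|v|^2)^{10}dxdv)$. Given $0\le g\le1$ with $\|g(t)\|_\star$ bounded, put
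\[
F=-\min\Big(1,\frac{M(f_0)}{M(g(t))}\Big)\nabla\phi_\eps[g],\qquad
A=\eps I+a_\eps*G(g),\qquad H=G(g)\,(b_\eps*g).
\]
Then $A\ge\eps I$, $|F|+|A|\le C_\eps$ and $|H|\le C_\eps g$. Consider the linear problem
\[
\partial_tf+v\cdot\nabla_xf+F\cdot\nabla_vf=\Div_v(A\nabla_vf-H),\qquad f(0)=f_0^\eps .
\]
It has a unique solution in $C_tL^2\cap L^2_{t,x}H^1_v$, and the chain rule holds for
this solution. As in \cite[Appendix A]{Deg}, existence follows from J.-L.~Lions's
theorem, and the chain rule and uniqueness follow by mollifying in $(t,x)$. Using
truncated weights, we obtain
\[
\frac d{dt}\|f\|_\star^2+\eps\|\nabla_vf\|_\star^2\le C'_\eps\big(\|f\|_\star^2+\|g\|_\star^2\big).
\]
Therefore $g\mapsto\min(f_+,1)$ maps the closed convex set
\[
\big\{0\le g\le1:\ \|g(t)\|_\star\le e^{C_\eps't}\|f_0^\eps\|_\star\big\}\subset L^2_{t,x,v}
\]
into itself. The image is relatively compact, by the averaging lemma, the $H^1_v$ bound
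and the weight. The map is continuous by uniqueness. Schauder's theorem gives a fixed
point, which is spherically symmetric if we restrict the set to such functions.

At a fixed point, $H=0$ wherever $f\notin(0,1)$. Testing with $f_-$ and $(f-1)_+$ gives
$0\le f\le1$, so $g=f$. Mass is conserved, so the prefactor in $F$ equals one. Thus
$f=f^\eps$ solves \eqref{eq:approx}.

\step{2}{A priori estimates}
The weight justifies test functions of quadratic growth. Since $a_\eps$ is even and
$a_\eps(z)z=0$, the collision term vanishes against $|v|^2$. With the continuity
equation, this gives
\[
\frac d{dt}\Big(\frac12\iint|v|^2f+\frac12\int\rho\phi_\eps\Big)=3\eps M(f_0^\eps).
\]
Moreover,
$|\int\rho\phi_\eps|\le C\|\rho\|_{L^{6/5}}^2\le C(\iint|v|^2f)^{1/2}$. So the kinetic
energy is bounded on $[0,1/\eps]$ independently of $\eps$, and the continuity equation
yields $\iint|x|^2f\le C(1+t)^2$.

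Let $h_\sigma(s)=\log\frac{s+\sigma}{1-s+\sigma}$, and test the equation with
$h_\sigma(f)-h_\sigma(0)$. The constant contributes only a multiple of the conserved
mass. The viscous term has a favourable sign, and the collision term is the integral in
$(t,x)$ of
\[
-\iint G_*h_\sigma'(f)\,\nabla f\cdot a_\eps\nabla f+\iint Gh_\sigma'(f)\,\nabla f\cdot a_\eps\nabla_*f_* .
\]
As $\sigma\to0$, $Gh'_\sigma(f)$ increases to $\one_{G>0}$. We use monotone convergence
in the first term and dominated convergence in the second, since $\nabla_vf\in L^2$ and
$a_\eps\in L^1$. The entropy terms converge because $\sqrt f\in L^1$. After
symmetrization,
\[
S(f^\eps(t))\ge S(f_0^\eps)+\int_0^t\!\!\int D_{\zeta_\eps}(f^\eps)\,dxds .
\]

\step{3}{Passing to the limit}
The moment bounds control $S(f^\eps(t))$ on bounded time intervals. By
\eqref{eq:DleD}, Proposition \ref{prop:compact} applies along a sequence $\eps\to0$.
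At each time, the second moments in $x$ and $v$ give weak convergence in $L^1$. Hence
the mass converges, and so does the potential energy, by the $L^{5/3}$ bound on $\rho$.
The second moments are lower semicontinuous, and the concave functional $S$ is upper
semicontinuous. All the requirements of Definition \ref{def:sol} follow.
\end{proof}

\section{Solutions without dissipation}\label{sec:rigid}

\begin{proposition}\label{prop:rigid}
Let $g$ be a weak solution of \eqref{eq:main} for $t\in\R$, with
$\Dd(g(t,x,\cdot))=0$ for a.e.\ $(t,x)$. If $\delta=0$, then $g=0$. If $\delta=1$, then
$g$ is a stellar configuration.
\end{proposition}

By Lemma \ref{lem:zero}, $Q(g)=0$, so $g$ solves the Vlasov equation with force
$F=-\nabla\phi$. By \eqref{eq:field}, the field $(v,F)$ is divergence free and belongs
to $L^\infty_tW^{1,1}_{loc}$. For such fields, $\beta(g)$ solves the same equation for
every $\beta\in C^1$ \cite{DL}, and hence for bounded pointwise limits of such $\beta$.
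Fix $\ell\in(0,1)$. Then $\gamma=\one_{g>\ell}$ satisfies
\begin{equation}\label{eq:vlasov}
\partial_t\gamma+v\cdot\nabla_x\gamma+F\cdot\nabla_v\gamma=0,\qquad
\gamma=\one_{|v-u(t,x)|<R(t,x)} ,
\end{equation}
where $u$ is the mean velocity of $g$. We take the weakly-$*$ continuous representative
of $\gamma$, which has finite mass at every time. We write $U=(u,R)$, with $U=0$ where
the ball is empty, and $\gamma_U$ for the indicator of the ball with parameters $U$.

So far $U$ is only measurable, and $F$ may be unbounded. Let $\Oo\subset\R^4$ be the
largest open set on which $U$ has a continuous representative with $R>0$. We denote by
$\mathcal Q_r(p)$ the Euclidean ball of $\R^4$ with centre $p$ and radius $r$.

\subsection{Partial regularity}

The moments of \eqref{eq:vlasov} form an overdetermined elliptic system for $U$. That a
kinetic equation without source can force regularity is known from other problems, such
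as \cite{JOP}. We use a Campanato iteration. The Caccioppoli inequality is replaced by
Serre's compensated integrability \cite{Ser}: \emph{if $A:\R^4\to\R^{4\times4}$ is
bounded, compactly supported, symmetric and positive semidefinite, and its row-wise
divergence is a finite measure, then}
\begin{equation}\label{eq:serre}
\int_{\R^4}(\det A)^{1/3}\le C\,\|\Div A\|_{\mathcal M}^{4/3}.
\end{equation}

\begin{lemma}\label{lem:reg}
For each $\bar U=(\bar u,\bar R)$ with $\bar R>0$ there is $\eta_0>0$ such that
\[
r\le\eta_0\quad\text{and}\quad\fint_{\mathcal Q_r(p)}\min(|U-\bar U|,1)\le\eta_0
\quad\Longrightarrow\quad p\in\Oo .
\]
In particular, $R=0$ a.e.\ outside $\Oo$. Moreover, $U\in W^{1,15/4}_{loc}(\Oo)$.
\end{lemma}
\begin{proof}
Constants may depend on $\bar U$. We rescale $(t,x)$ so that $\mathcal Q_r(p)$ becomes
$\mathcal Q_1$, leaving $v$ unchanged. The force is multiplied by $r$, and by
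\eqref{eq:field} the new force satisfies
$\kappa:=\|F\|_{L^1(\mathcal Q_1)}\le Cr^{1/5}$. Fix $U_0$ with
$|U_0-\bar U|\le\bar R/10$, and a cutoff $0\le\chi(v)\le1$ equal to one on
$B_{2\bar R}(\bar u)$. Put
\[
\sigma(t,x)=\int|\gamma-\gamma_{U_0}|\chi\,dv,\qquad e=\int_{\mathcal Q_1}\min(|U-U_0|,1).
\]

\step{1}{A reverse H\"older inequality}
Let $A=\int|\gamma-\gamma_{U_0}|\,\chi\,(1,v)\otimes(1,v)\,dv$. We claim that
\begin{equation}\label{eq:nondeg}
c\min(|U-U_0|,1)\le\sigma\le C\min(|U-U_0|,1),\qquad c\sigma I\le A\le C\sigma I .
\end{equation}
Let $\Sigma$ be the sphere with parameters $U_0$, and $n$ its outer normal. If
$U-U_0=s(W_u,W_R)$ with $|W|=1$ and $s\to0$, the measure
$s^{-1}|\gamma-\gamma_{U_0}|dv$ tends to $|W_R+W_u\cdot n|\,dS$ on $\Sigma$, uniformly
in $W$. This limit is not supported in a plane, which proves the claim for $|U-U_0|$
small. Otherwise $\sigma\ge c$, because a limit of balls is a ball, a half-space,
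$\emptyset$ or $\R^3$. A function bounded by one with integral at least $c$ cannot
concentrate near a plane. This proves \eqref{eq:nondeg}.

Next, $|\gamma-\gamma_{U_0}|=\gamma(1-2\gamma_{U_0})+\gamma_{U_0}$. We test
\eqref{eq:vlasov} with mollifications of $\chi\,(1,v)(1-2\gamma_{U_0})$, whose
gradients are bounded in $L^1_v$. This gives $|\Div A|\le C|F|$. Applying
\eqref{eq:serre} to $A$ times a cutoff in $(t,x)$, we obtain
\begin{equation}\label{eq:RH}
\|\sigma\|_{L^{4/3}(\mathcal Q_{3/4})}\le C(e+\kappa).
\end{equation}

\step{2}{Linearization}
Let $W=(U-U_0)\one_{|U-U_0|\le\bar R/10}$. For smooth compactly supported $\psi$,
\[
\int(\gamma-\gamma_{U_0})\psi\,dv=\int_\Sigma\psi\,(W_R+W_u\cdot n)\,dS+O(\sigma^2).
\]
We test \eqref{eq:vlasov} with the functions $\psi_l=\chi\,v^l$, $|l|\le2$, and find
\[
\mathcal L(\partial)W=\Div H+h,\qquad|H|\le C\sigma^2,\quad|h|\le C|F| ,
\]
where $\mathcal L$ is a first-order operator with constant coefficients and symbol
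\[
\mathcal L(\tau,\xi)W=\Big(\int_\Sigma(\tau+\xi\cdot v)(W_R+W_u\cdot n)\psi_l\,dS\Big)_l .
\]
This symbol is injective for $(\tau,\xi)\ne0$. Indeed, if all the integrals vanish, the
quadratic polynomial $(\tau+\xi\cdot v)(W_R+W_u\cdot n)$ vanishes on $\Sigma$, and a
sphere is not contained in two planes.

We multiply $W$ by a cutoff supported in $\mathcal Q_{3/4}$ and apply the multiplier
$(\mathcal L^*\mathcal L)^{-1}\mathcal L^*$, which is homogeneous of degree $-1$. On
$\mathcal Q_{1/2}$ this gives $W=W_1+W_2$, where $W_2$ collects the terms containing
derivatives of the cutoff. By the Calder\'on-Zygmund and Young inequalities,
\[
\|W_2\|_{C^1}\le Ce,\qquad
\|W_1\|_{L^{7/6}}\le C\big(\|\sigma^2\|_{L^{7/6}(\mathcal Q_{3/4})}+\kappa\big)\le C\big((e+\kappa)^{8/7}+\kappa\big).
\]
The last bound uses $\sigma\le C$ and \eqref{eq:RH}. The set where
$|U-U_0|>\bar R/10$ has measure at most $C(e+\kappa)^{4/3}$ in $\mathcal Q_{3/4}$.
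Hence, with $U_1=U_0+W_2(0)$, $\vartheta\le1/2$ and $e+\kappa\le1$,
\[
\vartheta^{-4}\int_{\mathcal Q_\vartheta}\min(|U-U_1|,1)\le C\vartheta e+C\vartheta^{-4}\big((e+\kappa)^{8/7}+\kappa\big).
\]

\step{3}{Iteration}
Fix $\vartheta$ with $C\vartheta\le1/4$. For $e+\kappa$ small, the right-hand side is
at most $e/2+C\kappa$, and $|U_1-U_0|\le Ce$. We iterate on the radii $\vartheta^jr$,
for which $\kappa\le C(\vartheta^jr)^{1/5}$. The excess $e$ decays geometrically, and
the $U_j$ stay close to $\bar U$ if $\eta_0$ is small. The same holds at every centre
in $\mathcal Q_{r/2}(p)$. By Campanato's argument, $U$ is H\"older continuous and close
to $\bar U$ there, so $p\in\Oo$. This applies at every Lebesgue point of $U$ with $R>0$.

\step{4}{Sobolev regularity}
The moment equations read $\Div\mathcal F(U)=F\cdot\mathcal G(U)$, with $\mathcal F$
and $\mathcal G$ smooth for $R>0$. Let $\varphi$ be a cutoff supported near a point of
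$\Oo$ where $U=U_0$. Let $D_h$ be a difference quotient in $(t,x)$ and $q=15/4$. Then
\[
\Div(\varphi D_h\mathcal F(U))=\varphi D_h(F\cdot\mathcal G(U))+D_h\mathcal F(U)\nabla\varphi
\]
is bounded in $W^{-1,q}$. Also $D_h\mathcal F(U)=(\mathcal F'(U_0)+o(1))D_hU$, where
$o(1)$ is uniformly small if $h$ and the support of $\varphi$ are small. The elliptic
estimate
$\|Z\|_{L^q}\le C\|\mathcal L(\partial)Z\|_{W^{-1,q}}+C\|Z\|_{W^{-1,q}}$, applied to
$Z=\varphi D_hU$, gives $\|Z\|_{L^q}\le o(1)\|Z\|_{L^q}+C$. Thus $U\in W^{1,q}$ near
the point.
\end{proof}

\subsection{Propagation of regularity}

The next lemma will show that the regular set can end only where $R$ vanishes.

\begin{lemma}\label{lem:prop}
Let $B\subset\R^3$ be an open ball. Suppose that $\gamma(t_0,x,\cdot)=\gamma_{\tilde U(x)}$
for a.e.\ $x\in B$, where $\tilde U$ is continuous and $\tilde R>0$ on $\overline B$.
Then $\{t_0\}\times\overline B\subset\Oo$.
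\end{lemma}
\begin{proof}
Fix $x_1\in\overline B$ and put $\bar U=\tilde U(x_1)$. After a Galilean change of
frame, $\bar u=0$. Let $\gamma^\infty$ be a weak-$*$ limit of
$\gamma^r=\gamma(t_0+rt,x_1+rx,v)$ as $r\to0$. The rescaled force tends to zero in
$L^\infty_tL^1_{loc}$, so $\gamma^\infty$ solves the free transport equation. Its datum
equals $\gamma_{\bar U}$ on a half-space $\{x\cdot e>0\}$, with $|e|=1$. Therefore
$\gamma^\infty=\gamma_{\bar U}$ on $\{(x-tv)\cdot e>0\}$. The convergence is strong in
$L^1_{loc}$ on this set, because $0\le\gamma^r\le1$ and the limit takes only the values
$0$ and $1$.

If $x\cdot e>-|t|\bar R$, the open set $\{v:(x-tv)\cdot e>0\}$ meets the sphere
$|v|=\bar R$. Balls that converge to $B_{\bar R}$ on such a set converge to it
everywhere. Hence $\gamma^\infty(t,x,\cdot)=\gamma_{\bar U}$ for a.e.\ such $(t,x)$.
Every line $t\mapsto x+tv$ enters this region, as $t\to+\infty$ or as $t\to-\infty$.
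So $\gamma^\infty=\gamma_{\bar U}$ everywhere, and the convergence is strong in
$L^1_{loc}$. By \eqref{eq:nondeg} and Lemma \ref{lem:reg}, $(t_0,x_1)\in\Oo$.
\end{proof}

\subsection{Classification}

We write $D_t=\partial_t+u\cdot\nabla_x$. Note that $\phi\le0$, and that $\phi$ is
continuous in $(t,x)$, since $\rho$ is bounded in $L^1$ and weakly continuous in
$L^{5/3}$.

\begin{lemma}\label{lem:struct}
Let $V$ be a connected component of $\{x:(t_0,x)\in\Oo\}$.
\begin{enumerate}
\item[a.] Near each point of $\{t_0\}\times V$ we have
$u=\alpha(t)+\omega(t)\times x+\lambda(t)x$, where the germs of $\alpha,\omega,\lambda$
at $t_0$ depend only on $V$, and
\begin{equation}\label{eq:euler}
\omega'=-2\lambda\omega,\qquad D_tR=-\lambda R,\qquad D_tu+\nabla(\tfrac12R^2+\phi)=0 .
\end{equation}
\item[b.] On $V$, $\frac12R^2+\phi$ agrees at time $t_0$ with a polynomial $P$ of
degree at most two, and $V$ is a connected component of $\{P-\phi(t_0)>0\}$.
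\item[c.] Either $\lambda=0$ near $t_0$, and then $P$ is convex, or $\rho(t_0)$ is
constant on $V$.
\end{enumerate}
\end{lemma}
\begin{proof}
By Lemma \ref{lem:reg} we may use the chain rule in \eqref{eq:vlasov}. For a.e.\ point
of $\Oo$ and every unit vector $n$, it gives
\[
D_tR+R\,n\cdot(\nabla u)n+n\cdot(D_tu+R\nabla R-F)=0 .
\]
The part odd in $n$ is the last equation of \eqref{eq:euler}. The even part says that
the symmetric part of $\nabla u$ equals $-(D_tR/R)I$. Thus $u(t,\cdot)$ is locally a
conformal Killing field,
\[
u=\alpha+\omega\times x+\lambda x+2(k\cdot x)x-|x|^2k ,
\]
whose coefficients are $W^{1,15/4}$ functions of $t$. The curl of $D_tu$ vanishes. Its
quadratic part is $24(k\cdot x)\,k\times x$, so $k=0$. Then
\[
D_tu=(\omega'+2\lambda\omega)\times x+\omega\times(\omega\times x)+(\lambda'+\lambda^2)x+\text{a function of }t,
\]
and \eqref{eq:euler} follows. The germs are locally constant on the connected set $V$.
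This proves a.

Consequently $\frac12R^2+\phi$ is locally a quadratic polynomial in $x$ for a.e.\ $t$,
and for all $t$ by continuity. It is convex when $\lambda=0$ near $t_0$. At time $t_0$
it is a single polynomial $P$ on $V$, so $U(t_0,\cdot)$ extends continuously to
$\overline V$. Suppose that $P-\phi(t_0)>0$ at some $x_1\in\partial V$. Take a point of
$V$ close to $x_1$, and the largest open ball centred there and contained in $V$. Lemma
\ref{lem:prop} shows that its closure lies in $V$, which is absurd. This proves b.

For c., let $X_t$ be the local flow of $u$, with $X_{t_0}$ the identity. It consists of
similarities, of ratio $s(t)$ with $s'=\lambda s$. By \eqref{eq:euler} and the
continuity equation $\partial_t\rho+\Div(\rho u)=0$,
\[
R(t)\circ X_t=s^{-1}R(t_0),\qquad\rho(t)\circ X_t=s^{-3}\rho(t_0).
\]
Since $\Delta\phi=\rho$, the distribution $\Delta(\frac12R^2)+\rho$ is locally constant
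in $x$ at each time. Pulling it back by $X_t$ and multiplying by $s^4$, we see that
$\Delta(\frac12R(t_0)^2)+s(t)\rho(t_0)$ is locally constant in $x$. If $s$ is not
identically one near $t_0$, subtracting two of these relations shows that $\rho(t_0)$
is locally constant.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:rigid}]
\step{1}{There is no state of positive temperature}
Suppose that the first alternative of Lemma \ref{lem:zero} holds on a set of positive
measure. We use the levels $\ell=1/j$ and indicate them by a subscript. By Lemma
\ref{lem:reg}, there is a point $(t_0,x_0)$ that belongs to $\Oo_j$ for all large $j$,
and at which $R_j\to\infty$. Let $V_j$ be the component containing $x_0$.

All the levels have the same velocity $u$. By \eqref{eq:euler} and continuity in time,
the polynomials $P_j$ differ by constants, and these constants tend to $+\infty$. By
Lemma \ref{lem:struct}.b, the sets $V_j$ increase to $\R^3$.

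If $\lambda=0$ near $t_0$, then $P_j$ is convex, so $P_j\ge P_j(x_0)$ on a closed
half-space containing $x_0$. For large $j$ we have $P_j(x_0)>0$. Since $\phi\le0$, the
half-space lies in $V_j$ and $R_j$ is bounded below on it. Otherwise, $\rho(t_0)$ is a
positive constant on every $V_j$, hence on $\R^3$. In both cases the mass is infinite,
a contradiction.

Thus $g=0$ if $\delta=0$. If $\delta=1$, then $g=\gamma$, and $\rho=\frac{4\pi}3R^3$.

\step{2}{Each component is a rigid star}
If $\rho(t_0)$ were constant on a component $V$, then $R$ could not vanish on
$\partial V$. We would have $V=\R^3$ and infinite mass. So $\lambda=0$ throughout
$\Oo$. By \eqref{eq:euler}, $\omega$ and $R$ are constant along the flow of $u$.

Let $\overline B$ be a closed ball in $V$. As long as it stays in $\Oo$, it moves
rigidly with constant angular velocity. The acceleration of its centre is the mean of
$F-\nabla\frac12R^2$ over the moving ball, which is bounded. So the motion and $U$ have
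limits at any finite time $t_1$, and by Lemma \ref{lem:prop} the limiting ball is again
in $\Oo$. The motion is therefore defined for all $t\in\R$. Overlapping balls have the
same motion, so all of $V$ is carried rigidly, and reversing time shows that its image
is a whole component. Property 2) of Definition \ref{def:star} follows from
\eqref{eq:euler} and Lemma \ref{lem:struct}.b.

Finally, the mass contained in $\Oo$ is independent of time and equals the total mass
for a.e.\ $t$. By weak lower semicontinuity, $g(t)$ vanishes outside $\Oo$ for every $t$.
\end{proof}

\section{Proof of Theorem \ref{thm:classical}}\label{sec:classical}

The total entropy production may be infinite, since the gas can spread over all of
$\R^3$. The following lemma, valid for both values of $\delta$, shows that it grows
slowly enough.

\begin{lemma}\label{lem:times}
Let $f$ be a dissipative solution. For $n\ge1$, let $\mathcal B_n$ be the union of
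$[0,n]$ and the set of $t>n$ such that $\int_{t-n}^{t+n}\int\Dd(f)\,dxds\ge1/n$.
\begin{enumerate}
\item[a.] $|\mathcal B_n\cap[0,T]|\le C_n\log(2+T)$ for all $T$.
\item[b.] If $t_n\notin\mathcal B_n$ and $x_n\in\R^3$, a subsequence of
$f(t_n,x_n+\cdot,\cdot)$ converges weakly in $L^1(B_L\times\R^3)$, for every $L$, to
$g(0)$, where $g$ is as in Proposition \ref{prop:rigid}.
\item[c.] If $E(f_0)<0$, statement 2) of Theorem \ref{thm:fermi} on
$\int_{B_{L_0}}\rho$ holds.
\end{enumerate}
\end{lemma}
\begin{proof}
We use $-f\log f\le\beta f+e^{-\beta}$ with
$\beta=|v|^2+|x|^2/(1+t)^2+3\log(1+t)$, and also $-(1-f)\log(1-f)\le f$ if $\delta=1$.
This gives $S(f(t))\le C\log(2+t)$. Hence
\[
\int_0^T\!\!\int\Dd(f)\,dxdt\le C\log(2+T),
\]
and a.\ follows from Fubini's theorem and Chebyshev's inequality.

For b., apply Proposition \ref{prop:compact} to $f(t_n+t,x_n+x,v)$, with $\eps_n=0$ and
$I=\R$. The limit $g$ has $\Dd(g)=0$ a.e. The energy bound turns weak-$*$ convergence
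at $t=0$ into the stated convergence.

For c., we split the potential energy according to whether $|x-x'|$ is less than $r$,
greater than $L_0$, or in between. By \eqref{eq:field} and Young's inequality,
\[
|E(f_0)|\le\frac1{8\pi}\iint\frac{\rho(t,x)\rho(t,x')}{|x-x'|}\,dxdx'
\le Cr^{7/5}+\frac C{L_0}+\frac Cr\sup_{x_0}\int_{B_{L_0}(x_0)}\rho(t).
\]
It remains to take $r$ small and $L_0$ large.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:classical}]
Suppose that such a solution exists. By Lemma \ref{lem:times}.a we can choose
$t_n\notin\mathcal B_n$, and we take $x_n=x(t_n)$. By parts b.\ and c., the limit $g$
has mass at least $c$ in $B_{L_0}$ at time zero. But $g=0$ by Proposition
\ref{prop:rigid}, a contradiction.
\end{proof}

\section{Proof of Theorem \ref{thm:fermi}}\label{sec:fermi}

\begin{proof}[Proof of Theorem \ref{thm:fermi}]
Existence is Proposition \ref{prop:exist}, and 2) is Lemma \ref{lem:times}.c. We claim
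that 1) holds with $\mathcal B=\mathcal B_n$ for some $n$. If not, there are
$t_n\notin\mathcal B_n$ and $x_n$ such that $f^n=f(t_n,x_n+\cdot,\cdot)$ is at distance
greater than $\eta$ in $L^1(B_L\times\R^3)$ from $g(0)$, for every stellar
configuration $g$. By Lemma \ref{lem:times}.b and Proposition \ref{prop:rigid}, a
subsequence converges weakly to $g(0)$ for one such $g$. Since $g(0)$ is an indicator
function and $0\le f^n\le1$,
\[
\iint_{B_L\times\R^3}|f^n-g(0)|=\iint_{B_L\times\R^3}(f^n-g(0))(1-2g(0))\longrightarrow0 .
\]
This is a contradiction.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:radial}]
We repeat the argument with $x_n=0$. The limit $g$ is spherically symmetric, so each
star is a ball or a shell centred at the origin, possibly unbounded, and its rigid
velocity field is zero. Thus $\frac12R^2=\mu-\phi$ on each star. Since $\phi$ is
nondecreasing in $|x|$ and $R$ vanishes on the boundary, a star has no inner boundary.
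It cannot be all of $\R^3$, because then $\mu\ge0$ and $R^2\ge c/|x|$ at infinity,
which gives infinite mass. Hence $g=W_M$ for some $M\le M(f_0)$.

By Newton's theorem, the matter outside $B_L$ contributes $O(1/L)$ to the potential
energy. So the potential energy of $f(t_n)$ converges to that of $W_M$. The kinetic
energy is lower semicontinuous, and therefore $-c_*M^{7/3}=E(W_M)\le E(f_0)$.
\end{proof}

\end{document}
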